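\documentclass[a4paper,11pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm, enumerate}

\newcommand{\Mat}{\operatorname{M}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\II}{\mathrm{II}_1}

\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\calM{\mathcal{M}}
\def\calN{\mathcal{N}}
\def\calR{\mathcal{R}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]

\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\title{Products of four symmetries in a von Neumann algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
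We prove that every unitary in a von Neumann algebra of type $\II$ is the product of four symmetries.
This is optimal, and it was the missing case in the extension of the Halmos--Kakutani theorem to von Neumann algebras.
We also prove that every such unitary is a single commutator of unitaries, and that the projective unitary group of a
$\II$ factor is the square of a conjugacy class.
These results come from a criterion, sharp up to a universal constant, for a product of conjugacy classes to be the whole unitary group.
\end{abstract}

\section{Introduction}

\subsection{The problem}

How many involutions are needed to factorize a linear transformation? In the classical situations the answer is four.
Gustafson, Halmos and Radjavi \cite{GHR} proved this for matrices with determinant $\pm 1$, and de Seguins Pazzis \cite{dSP}
proved it for all automorphisms of an infinite-dimensional vector space.
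The same holds for unitary operators and \textbf{symmetries}, i.e.\ unitary involutions.
Here the result is due to Halmos and Kakutani \cite{HK} in infinite dimension, and to Radjavi \cite{Radjavi}
for unitary matrices with determinant $\pm 1$.

This article deals with the same question when the dimension is \emph{continuous}.
Let $\calM$ be a von Neumann algebra, with unitary group $\U(\calM)$. It is the direct sum of a finite algebra of type I,
a properly infinite algebra, and an algebra of type $\II$. The first summand behaves like a matrix algebra.
For the second one, Fillmore \cite{Fillmore} proved in 1966 that every unitary is the product of four symmetries.

The type $\II$ has resisted. In 1967, Broise \cite{Broise} proved that the unitary group of a $\II$ factor
is generated by its symmetries, and also by its commutators. Uniform bounds on the number of factors can be found in the work of
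Dowerk and Thom \cite{DT}. To our knowledge, the best result so far is that of Bhat, Nayak and Shankar \cite{BNS}:
in type $\II$, six symmetries always suffice, and four suffice for unitaries with finite spectrum.
Thus the products of four symmetries are dense, and the optimal number is $4$, $5$ or $6$.

Both classical methods break down in this setting. In infinite dimension, one pushes an error to infinity along a sequence of
subspaces of equal size, and a finite trace leaves no room for this. In finite dimension, one rearranges eigenvalues.
In a $\II$ factor, however, two unitaries with the same spectral distribution are in general only \emph{approximately} conjugate,
so that rearrangements yield only approximate factorizations.

\subsection{Main results}

Our first theorem determines the optimal number.

\begin{theo}\label{theo4}
In a von Neumann algebra of type $\II$, every unitary is the product of four symmetries.
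\end{theo}

Three symmetries are not enough, for the reason found in \cite{HK}. If a scalar $\lambda$ equals a product $s_1s_2s_3$ of symmetries,
then $\lambda s_3=s_1s_2$ is conjugate to its inverse, and squaring gives $\lambda^4=1$.
Together with the known cases, Theorem \ref{theo4} yields a statement with no assumption on the algebra.

\begin{cor}\label{corall}
In any von Neumann algebra, every finite product of symmetries is the product of four symmetries.
\end{cor}

In \cite{dSP}, it is asked whether every automorphism of an infinite-dimensional vector space is the product of two direct sums of
bilateral shifts, with the aim of writing automorphisms as commutators. We solve the unitary version of both problems in continuous dimension.
The role of the bilateral shift is played by a \textbf{Haar unitary}, i.e.\ a unitary whose spectral distribution is uniform on the unit circle $\T$.

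\begin{theo}\label{theocomm}
In a von Neumann algebra of type $\II$, every unitary equals $aba^{-1}b^{-1}$ for some unitaries $a$ and $b$.
\end{theo}

\begin{theo}\label{theo2}
Let $\calM$ be a $\II$ factor.
\begin{enumerate}[(a)]
\item There is a Haar unitary $v \in \calM$, conjugate to its inverse, such that every non-scalar unitary of $\calM$
is the product of two conjugates of $v$.
\item Let $\omega_1$ and $\omega_2$ be non-trivial elements of a free group. Then every unitary of $\calM$ is the product of a value of
the word $\omega_1$ on $\U(\calM)$ and a value of the word $\omega_2$ on $\U(\calM)$.
\end{enumerate}
\end{theo}

For a $\II$ factor, the group $\PU(\calM):=\U(\calM)/\T$ is simple \cite{Harpe}.
The last two theorems establish for this group the analogues of three well-known statements on finite simple groups:
Ore's conjecture (proved in \cite{LOST}), Thompson's conjecture that the group is the square of a conjugacy class,
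and the solution of the Waring problem \cite{LST}.

All the above results are derived from a theorem on products of conjugacy classes.
Throughout, conjugation is by unitaries of the algebra under consideration, and $\Cl(u)$ denotes the conjugacy class of $u$.

\begin{Def}
Let $\calM$ be a $\II$ factor with normalized trace $\tau$. The \textbf{length} of $u \in \U(\calM)$ is
$$\ell(u):=\min_{\lambda \in \T} \tau\bigl(|u-\lambda|\bigr).$$
\end{Def}

The length is subadditive, invariant under conjugation and at most $2$. It vanishes only on scalars.

\begin{theo}[Covering Theorem]\label{theocover}
There is a universal constant $C$ with the following property. If $\calM$ is a $\II$ factor and $u_1,\dots,u_k \in \U(\calM)$ satisfy
$\ell(u_1)+\cdots+\ell(u_k) \geq C$, then
$$\Cl(u_1)\cdots\Cl(u_k)=\U(\calM).$$
\end{theo}

Only the value of $C$ can be improved. Indeed, a symmetry with trace zero has length $1$, so the conclusion implies $\sum_j \ell(u_j) \geq 1$.
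The closest earlier result is the bounded normal generation theorem of Dowerk and Thom \cite{DT}.
It expresses every element of $\PU(\calM)$ as a product of conjugates of $u$ and $u^{-1}$, with a number of factors of order
$|\log \ell(u)|/\ell(u)$ when $\ell(u)$ is small.
Theorem \ref{theocover} removes the logarithm, and thereby matches the theorems of Liebeck and Shalev \cite{LS} and of Rodgers and Saxl \cite{RS}
on finite simple groups and special linear groups.
What matters most for our applications is that the classes may be unrelated to one another and that no inverses occur.

Two problems are left open. We do not characterize the products of three symmetries in a $\II$ factor,
and we do not know whether a single word value always suffices in Theorem \ref{theo2}(b).

\subsection{Strategy}

Let $u$ be a non-scalar unitary in a $\II$ factor. We cut $u$ into a large number $k$ of diagonal blocks of equal size,
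each with nearly the same distribution as $u$. By the Covering Theorem, the blocks can be conjugated so that their product is exactly $1$.
From there $u$ can be treated like a diagonal matrix with determinant $1$, by the telescoping argument of \cite{HK,Radjavi} for symmetries,
and by that of Got\^o \cite{Goto} for commutators.

The proof of the Covering Theorem is organized around the following notion.

\begin{Def}
A unitary in a $\II$ factor is \textbf{balanced} if, for each of the four open quadrants of $\C$, the corresponding spectral projection has trace
greater than $1/6$.
\end{Def}

This is an open condition on the distribution, so balanced unitaries can be produced by approximate methods.
Nevertheless, it has an exact consequence:

\begin{theo}\label{theo16}
If $u_1,\dots,u_{16}$ are balanced unitaries in a $\II$ factor $\calM$, then $\Cl(u_1)\cdots \Cl(u_{16})=\U(\calM)$.
\end{theo}

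The reason is that a balanced unitary moves some projection of trace $1/6$ onto an exactly orthogonal one.
(Exact scalar compressions in $\II$ factors also appear in \cite{WFY}.)
It follows that a product of conjugates of eight balanced unitaries can be prescribed on more than half of the space.
The uncontrolled part is then smaller than the controlled one, and it can be passed along a sequence of corners whose traces decrease geometrically.
Such sequences of corners go back to Broise \cite{Broise} and to Fack and de la Harpe \cite{FH}.

\subsection{Structure of the article}

Section \ref{balancedsection} contains the proof of Theorem \ref{theo16}.
In Section \ref{coversection}, we find a balanced unitary in every product of classes with large total length, and we obtain the Covering Theorem.
Section \ref{factorsection} gives the applications to factors, and Section \ref{generalsection} deals with algebras that have a non-trivial center.

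\section{On balanced unitaries}\label{balancedsection}

\subsection{Basic facts}

Until the end of Section \ref{factorsection}, $\calM$ is a $\II$ factor with normalized trace $\tau$.
The \textbf{distribution} of $u \in \U(\calM)$ is the probability measure $\mu_u : E \mapsto \tau(1_E(u))$ on $\T$.
If $p$ is a nonzero projection, the corner $p\calM p$ is a $\II$ factor.
For a unitary of a corner, the distribution, the length and the property of being balanced always refer to the normalized trace of that corner.

We use the following standard facts freely (see \cite{KR} for the general theory).
\begin{itemize}
\item A projection has subprojections of every smaller trace, projections with equal traces are equivalent, and every partial isometry extends to a unitary.
Hence two countable partitions of $1$ into projections with matching traces are conjugate.
\item Every unitary lies in a von Neumann subalgebra isomorphic to $L^\infty[0,1]$, on which $\tau$ is the Lebesgue integral.
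\item $\calM$ contains a unital copy of the hyperfinite $\II$ factor $\calR$, and hence one of $\Mat_k(\C)$ for each $k\geq 1$.
\end{itemize}
By cutting $\T$ into small arcs, one deduces from the first fact that if $\mu_u=\mu_v$ then $v$ is a norm limit of conjugates of $u$.

\begin{lemma}[Splitting Lemma]\label{splitlemma}
Let $u \in \U(\calM)$, let $\mathcal{P}$ be a finite Borel partition of $\T$, and let $(p_n)$ be a finite or countable family of nonzero projections with sum $1$.
Then $u$ is conjugate to some $\bigoplus_n u_n$ in which $u_n \in \U(p_n\calM p_n)$ and
$\mu_{u_n}(E)=\mu_u(E)$ for all $n$ and all $E \in \mathcal{P}$.
In particular, if $u$ is balanced then all the $u_n$ can be taken balanced.
\end{lemma}

\begin{proof}
Work in a copy of $L^\infty[0,1]$ that contains $u$. For $E \in \mathcal{P}$, split $1_E(u)$ into projections $q_{E,n}$ with traces $\mu_u(E)\,\tau(p_n)$.
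The projections $q_n:=\sum_E q_{E,n}$ commute with $u$, have sum $1$, and satisfy $\tau(q_n)=\tau(p_n)$.
It remains to conjugate by a unitary that carries each $q_n$ to $p_n$.
\end{proof}

\subsection{Products of two balanced classes}

Given a projection $p$, a \textbf{$p$-frame} is an element $x \in \calM$ such that $x^*x=p$.

\begin{lemma}\label{isotropiclemma}
Let $u$ be a balanced unitary and $p$ be a projection with trace $1/6$. Then there is a $p$-frame $x$ such that $x^*ux=0$.
\end{lemma}

\begin{proof}
Write $u=h+ih'$ with $h$ and $h'$ selfadjoint, and number the quadrants counterclockwise in the usual way.
The $j$-th quadrant includes a closed arc $E_j$ with $\mu_u(E_j) \geq 1/6$.
Choose a projection $e_j \leq 1_{E_j}(u)$ that commutes with $u$ and has trace $1/6$, and a $p$-frame $v_j$ with $v_jv_j^*=e_j$.
Both $he_j$ and $h'e_j$ are invertible in $e_j\calM e_j$, and each is either positive or negative. Set
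$$x_j:=|he_j|^{-1/2}v_j, \qquad x_+:=x_1+x_2, \qquad x_-:=x_3+x_4.$$
Then $x_j^*hx_j$ equals $p$ for $j \in \{1,4\}$, and $-p$ for $j \in \{2,3\}$.
The $e_j$ are pairwise orthogonal and commute with $u$, so all the cross terms vanish and we get
$$x_+^*ux_+=ic_+, \qquad x_-^*ux_-=-ic_-, \qquad x_+^*ux_-=x_-^*ux_+=0,$$
where $c_+$ and $c_-$ are positive and invertible in $p\calM p$.
Hence $z:=x_+c_+^{-1/2}+x_-c_-^{-1/2}$ satisfies $z^*uz=ip-ip=0$.
Moreover $z^*z$ is invertible in $p\calM p$, so we can take $x:=z(z^*z)^{-1/2}$.
\end{proof}

\begin{lemma}\label{transitivelemma}
Let $u_1,u_2$ be balanced unitaries, $p$ be a projection with trace $1/6$, and $y,y'$ be $p$-frames.
Then $wy=y'$ for some $w \in \Cl(u_1)\Cl(u_2)$.
\end{lemma}

\begin{proof}
First, let $u$ be balanced and let $z,z'$ be $p$-frames with orthogonal ranges. Take $x$ as in Lemma \ref{isotropiclemma}.
Then $x$ and $ux$ are also $p$-frames with orthogonal ranges. Hence $zx^*+z'(ux)^*$ is a partial isometry, which we extend to a unitary $g$.
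We have $gx=z$ and $gux=z'$, so that $(gug^*)z=z'$.

Now, the supremum of the range projections of $y$ and $y'$ has trace at most $1/3$.
Hence some $p$-frame $y''$ has its range orthogonal to both.
By the first step, a conjugate of $u_2$ takes $y$ to $y''$, and a conjugate of $u_1$ takes $y''$ to $y'$.
\end{proof}

\subsection{Prescribing a product on a large corner}

\begin{prop}\label{cornerprop}
Let $r \geq 1$, let $u_1,\dots,u_{2r}$ be balanced unitaries, and let $p$ be a projection with trace $1-(5/6)^r$.
For every $y \in \U(\calM)$, there exists $x \in \Cl(u_1)\cdots\Cl(u_{2r})$ such that $xp=yp$.
\end{prop}

\begin{proof}
We use induction on $r$, for all $\II$ factors at once. The case $r=1$ is Lemma \ref{transitivelemma}, applied to the $p$-frames $p$ and $yp$.

Let $r \geq 2$. Choose a projection $e \leq p$ with trace $1/6$, and set $f:=1-e$.
By the Splitting Lemma, we can assume that $u_j=a_j \oplus b_j$ for all $j \geq 3$, where $a_j \in \U(e\calM e)$ and $b_j$ is a balanced unitary of $f\calM f$.
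Set $a:=a_3\cdots a_{2r}$. Both $e$ and $ya^*$ are $e$-frames, so Lemma \ref{transitivelemma} yields $w \in \Cl(u_1)\Cl(u_2)$ such that $we=ya^*$.
Then $w^*ye=a$. Thus the unitary $w^*y$ conjugates $e$ to $aa^*=e$, and hence
$$w^*y=a \oplus y' \quad \text{for some } y' \in \U(f\calM f).$$
The projection $p-e$ has normalized trace $1-(5/6)^{r-1}$ in $f\calM f$.
By induction, there is an element $b$ in the product of the classes of $b_3,\dots,b_{2r}$ in $\U(f\calM f)$ such that $b(p-e)=y'(p-e)$.
Then $x:=w(a \oplus b)$ belongs to $\Cl(u_1)\cdots\Cl(u_{2r})$, and $xp=w(a \oplus y')p=yp$.
\end{proof}

We apply this with $r=4$, because $(5/6)^4=625/1296$ is less than $1/2$. Set
$$\rho:=\frac{(5/6)^4}{1-(5/6)^4}=\frac{625}{671}<1.$$

\begin{cor}\label{cor8}
Let $u_1,\dots,u_8$ be balanced unitaries, and let $p,q$ be projections such that $p+q=1$ and $\tau(q)=\rho\,\tau(p)$.
For every $z \in \U(p\calM p)$, there exists $z' \in \U(q\calM q)$ such that $z \oplus z' \in \Cl(u_1)\cdots\Cl(u_8)$.
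\end{cor}

\begin{proof}
Proposition \ref{cornerprop}, applied to $y:=z \oplus q$, gives an element $x$ of the product such that $xp=z$.
Then $xpx^*=p$, so $x$ has the required form.
\end{proof}

\subsection{Proof of Theorem \ref{theo16}}

Let $y \in \U(\calM)$. Since $\rho<1$, we can choose projections $(p_n)_{n \geq 1}$ that commute with $y$, have sum $1$, and satisfy
$\tau(p_n)=(1-\rho)\rho^{n-1}$. Write $y=\bigoplus_n y_n$ accordingly, and set $q_n:=p_n+p_{n+1}$.
We have two partitions
$$1=q_1+q_3+q_5+\cdots \qquad \text{and} \qquad 1=p_1+q_2+q_4+\cdots.$$
By the Splitting Lemma, we can assume that $u_1,\dots,u_8$ are block-diagonal for the first one, that $u_9,\dots,u_{16}$ are block-diagonal for the second one,
and that all their blocks are balanced.

We construct unitaries $a_n,b_n$ of $p_n\calM p_n$ such that $a_nb_n=y_n$.
Let $b_1$ be the product of the $p_1$-blocks of $u_9,\dots,u_{16}$.
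Then, for $n=1,2,\dots$ in turn, apply Corollary \ref{cor8} in the factor $q_n\calM q_n$ as follows.
\begin{itemize}
\item If $n$ is odd, then $b_n$ is already defined. Set $a_n:=y_nb_n^*$, and conjugate the $q_n$-blocks of $u_1,\dots,u_8$ so that their product has the form
$a_n \oplus a_{n+1}$. This defines $a_{n+1}$.
\item If $n$ is even, then $a_n$ is already defined. Set $b_n:=a_n^*y_n$, and conjugate the $q_n$-blocks of $u_9,\dots,u_{16}$ so that their product has the form
$b_n \oplus b_{n+1}$. This defines $b_{n+1}$.
\end{itemize}
For a fixed $j$, each block of $u_j$ has been conjugated at most once. The conjugating unitaries lie in pairwise orthogonal corners,
so their direct sum (completed by $p_1$ if $j \geq 9$) is a unitary of $\calM$. Therefore
$$\bigoplus_n a_n \in \Cl(u_1)\cdots\Cl(u_8) \qquad \text{and} \qquad \bigoplus_n b_n \in \Cl(u_9)\cdots\Cl(u_{16}).$$
The product of these two unitaries is $y$, which proves Theorem \ref{theo16}.

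\section{Products of arbitrary conjugacy classes}\label{coversection}

\subsection{Making the trace small}

The first step is commutative. For a random variable $X$ with values in $\T$, set $\ell(X):=\min_{\lambda \in \T}\E|X-\lambda|$.
A \textbf{coupling} of $X_1,\dots,X_k$ is a list $Y_1,\dots,Y_k$ of random variables on a common probability space such that each $Y_j$ has the law of $X_j$.

\begin{lemma}\label{couplinglemma}
If $\ell(X_1)+\cdots+\ell(X_k) \geq 2$, then some coupling satisfies $|\E(Y_1\cdots Y_k)| \leq e^{-1/80}$.
\end{lemma}

\begin{proof}
After multiplying each variable by a constant in $\T$, we can assume that $\E X_j=1-\varepsilon_j$ with $\varepsilon_j \in [0,1]$.
If $\sum_j \varepsilon_j \geq 1/80$, then independent variables work. Assume now that $\sum_j \varepsilon_j<1/80$.

Choose a non-decreasing function $h_j : (0,1) \to (-\pi,\pi]$ such that $e^{ih_j}$ has the law of $X_j$.
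Since $t^2 \leq 5(1-\cos t)$ on $[-\pi,\pi]$, we have
\begin{equation}\label{variance}
\sum_{j=1}^k \int_0^1 h_j^2 \leq 5\sum_{j=1}^k \varepsilon_j \leq \frac{1}{16}.
\end{equation}
Set
$$m_j:=\int_0^1 h_j \qquad \text{and} \qquad d_j:=\int_{1/2}^1 h_j-\int_0^{1/2}h_j=\int_0^1 \bigl|h_j-h_j(1/2)\bigr|.$$
The first expression of $d_j$ and \eqref{variance} give $d_j \leq 1/4$. The second one gives $d_j \geq \ell(X_j)$.
As $\sum_j d_j \geq 2>\pi/2$, some partial sum $d:=d_1+\cdots+d_r$ satisfies $|d-\pi/2| \leq 1/4$.

Let $\sigma$ be a uniform random sign. Conditionally on $\sigma$, take independent variables $T_1,\dots,T_k$ as follows.
For $j \leq r$, the variable $T_j$ is uniform on $(1/2,1)$ if $\sigma=1$, and on $(0,1/2)$ if $\sigma=-1$. For $j>r$, it is uniform on $(0,1)$.
Unconditionally, each $T_j$ is uniform on $(0,1)$, so the variables $Y_j:=e^{ih_j(T_j)}$ form a coupling. Write
$$\sum_{j=1}^k h_j(T_j)=\sum_{j=1}^k m_j+\sigma d+Z.$$
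Conditionally on $\sigma$, the variable $Z$ is the sum of the independent centered variables $h_j(T_j)-\E(h_j(T_j)\mid\sigma)$.
Hence $\E Z^2 \leq 1/16$ by \eqref{variance}, and
$$|\E(Y_1\cdots Y_k)| \leq |\E\, e^{i\sigma d}|+\E|Z| \leq |\cos d|+\frac14 \leq \frac12 \leq e^{-1/80}. \qedhere$$
\end{proof}

\begin{Rem}\label{groupingremark}
A list of numbers in $[0,2]$ with sum at least $n(L+2)$ can be cut into $n$ consecutive segments, each with sum at least $L$.
It suffices to end each of the first $n-1$ segments as soon as its sum reaches $L$.
\end{Rem}

\begin{cor}\label{smalltracecor}
Let $n\geq 1$, and let $u_1,\dots,u_k \in \U(\calM)$ satisfy $\sum_j \ell(u_j) \geq 4n$.
Then some $a \in \Cl(u_1)\cdots\Cl(u_k)$ satisfies $|\tau(a)| \leq 2e^{-n/80}$.
\end{cor}

\begin{proof}
Cut the list into $n$ segments, each with total length at least $2$. Apply Lemma \ref{couplinglemma} to each segment, and make the $n$ couplings independent.
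This yields variables $Y_j$ with laws $\mu_{u_j}$ such that $|\E(Y_1\cdots Y_k)| \leq e^{-n/80}$.
We can realize them on $[0,1]$, and hence view them as unitaries of $\calM$.
Each $Y_j$ is then a norm limit of conjugates of $u_j$, and the result follows.
\end{proof}

\subsection{From small traces to balanced unitaries}

Commuting factors cannot suffice in general, since a product of commuting symmetries is never balanced.
We use the following consequence of Voiculescu's asymptotic freeness theorem (\cite{Voiculescu}, see also \cite[Section 4.3]{HP}).
If $A_n,B_n \in \U(n)$ have distributions that converge weakly to $\mu$ and $\nu$, then there exist $W_n \in \U(n)$ such that the
joint $*$-moments of $(A_n,W_nB_nW_n^*)$ converge to those of a free pair of unitaries with distributions $\mu$ and $\nu$.

\begin{lemma}\label{freelemma}
There is a universal constant $\varepsilon>0$ such that $\Cl(a)\Cl(b)$ contains a balanced unitary whenever
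$a,b \in \U(\calM)$ satisfy $|\tau(a)| \leq \varepsilon$ and $|\tau(b)| \leq \varepsilon$.
\end{lemma}

\begin{proof}
The probability measures on $\T$ that give mass greater than $1/6$ to each open quadrant form a weakly open set, which contains the uniform measure.
Hence there exist an integer $J$ and a real number $\eta>0$, both universal, such that a unitary $x$ is balanced as soon as
$|\tau(x^j)|<\eta$ for $1 \leq j \leq J$. Choose $\varepsilon>0$ with $(1+\varepsilon)^{2J}-1<\eta$.

Let $a,b$ be as stated, and let $(A,B)$ be a free pair of unitaries with distributions $\mu_a$ and $\mu_b$, in some von Neumann algebra with a trace $\varphi$.
By freeness, the element $\bigl((A-\varphi(A))(B-\varphi(B))\bigr)^j$ has trace zero for all $j\geq 1$. Expanding it gives
$$\bigl|\varphi\bigl((AB)^j\bigr)\bigr| \leq (1+\varepsilon)^{2j}-1<\eta \qquad (1 \leq j \leq J).$$

For each $n$, fix a unital copy of $\Mat_n(\C)$ in $\calM$.
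Viewed in $L^\infty[0,1]$, the unitary $a$ is the $L^2$-limit of a sequence of unitaries whose $n$-th term is constant on each interval $((l-1)/n,l/n)$.
Hence there are conjugates $a_n$ of $a$ and diagonal unitaries $A_n \in \Mat_n(\C)$ such that $\|a_n-A_n\|_2 \to 0$, where $\|x\|_2:=\tau(x^*x)^{1/2}$.
Define $b_n$ and $B_n$ likewise, and take $W_n$ as in Voiculescu's theorem.
Then $\tau\bigl((a_nW_nb_nW_n^*)^j\bigr)$ converges to $\varphi((AB)^j)$ for each $j$. Thus $a_nW_nb_nW_n^*$ is balanced for large $n$.
\end{proof}

\subsection{Proof of Theorem \ref{theocover}}

Take $\varepsilon$ as in Lemma \ref{freelemma}, and fix $n\geq 1$ such that $2e^{-n/80} \leq \varepsilon$. Set
$$K:=2(4n+2) \qquad \text{and} \qquad C:=16(K+2).$$
Note that a product of conjugacy classes is stable under conjugation.

By Remark \ref{groupingremark}, a list of unitaries with total length at least $K$ splits into two segments to which Corollary \ref{smalltracecor} applies.
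By Lemma \ref{freelemma}, the product of the classes in such a list contains a balanced unitary.
A list with total length at least $C$ splits into sixteen segments with total length at least $K$.
The product of its classes therefore includes a product of sixteen balanced classes, which equals $\U(\calM)$ by Theorem \ref{theo16}.

\section{Decompositions in a factor}\label{factorsection}

\subsection{The case of scalars}

Scalars have length zero, so they need a separate treatment. We use a classical model, in which the circle is acted upon by rotations and reflections.

\begin{lemma}\label{scalarlemma}
Let $\Lambda$ be a countably infinite subgroup of $\T$. There is a Haar unitary $v \in \calM$ such that, for all $\lambda \in \Lambda$,
the unitary $\lambda v$ is conjugate to $v$ and is the product of two symmetries.
\end{lemma}

\begin{proof}
The transformations $z \mapsto \lambda z^{\pm 1}$ of $\T$, with $\lambda \in \Lambda$, form a countable solvable group $G$.
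Its action preserves the uniform measure, is essentially free, and is ergodic because $\Lambda$ is dense.
Hence $L^\infty(\T) \rtimes G$ is an injective $\II$ factor with separable predual.
By Connes's theorem \cite{Connes} it is isomorphic to $\calR$, so it embeds unitally in $\calM$.

Let $v \in L^\infty(\T)$ be the function $z \mapsto z$, and let $\lambda \in \Lambda$. A rotation conjugates $v$ to $\lambda v$.
The reflection $z \mapsto \lambda^{-2}z^{-1}$ is implemented by a symmetry $s$ such that $s(\lambda v)s=(\lambda v)^*$.
Then $s\lambda v$ is a symmetry, and $\lambda v=s\,(s\lambda v)$.
\end{proof}

Given $\lambda \in \T$, choose $\Lambda$ containing $\lambda$ and write $\lambda=(\lambda v)\,v^{-1}$. This gives:

\begin{cor}\label{scalarcor}
Every scalar unitary of $\calM$ is the product of four symmetries, and is a commutator in $\U(\calM)$.
\end{cor}

\subsection{A telescoping form for non-scalar unitaries}

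\begin{prop}\label{telescopeprop}
Let $u \in \U(\calM)$ be non-scalar, and let $k \geq 2C/\ell(u)$ be an integer.
Identify $\calM$ with $\Mat_k(\calN)$, for a $\II$ factor $\calN$, by means of any system of matrix units.
Then there exist $w_0,\dots,w_k \in \U(\calN)$ such that $w_0=w_k=1$ and $u$ is conjugate to
$$\diag(w_1w_0^*,\,w_2w_1^*,\dots,w_kw_{k-1}^*).$$
\end{prop}

\begin{proof}
Apply the Splitting Lemma to the diagonal matrix units and to a partition of $\T$ into arcs of diameter at most $\ell(u)/2$.
This yields a conjugate $\diag(u_1,\dots,u_k)$ of $u$.
For $\lambda \in \T$, the integrals of $z \mapsto |z-\lambda|$ against $\mu_u$ and $\mu_{u_j}$ differ by at most $\ell(u)/2$.
Hence $\ell(u_j) \geq \ell(u)/2$ for all $j$, and $\sum_j \ell(u_j) \geq C$.

By the Covering Theorem in $\calN$, we can replace each $u_j$ with a conjugate so that $u_k\cdots u_1=1$.
It remains to set $w_j:=u_j\cdots u_1$.
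\end{proof}

\subsection{Products of four symmetries}

The next lemma is the argument of \cite{HK,Radjavi}, written with non-commuting entries.

\begin{lemma}\label{foursymlemma}
Let $\calN$ be any von Neumann algebra, and let $w_0,\dots,w_k \in \U(\calN)$ satisfy $w_0=1$ and $w_k^2=1$.
Then $\diag(w_1w_0^*,\dots,w_kw_{k-1}^*)$ is the product of four symmetries of $\Mat_k(\calN)$.
\end{lemma}

\begin{proof}
Consider the $k$ by $k$ matrices
$$D_1:=\diag(w_1,w_1^*,w_3,w_3^*,\dots) \quad \text{and} \quad D_2:=\diag(w_0^*,w_2,w_2^*,w_4,\dots).$$
The $j$-th diagonal entry of $D_1D_2$ is $w_jw_{j-1}^*$ if $j$ is odd, and its conjugate $w_{j-1}^*w_j$ if $j$ is even.
Hence $D_1D_2$ is conjugate to the given matrix.
Each of $D_1$ and $D_2$ is a direct sum of blocks of size $1$ that are symmetries (namely $w_0^*$ or $w_k$) and of blocks of the form
$$\begin{bmatrix} w & 0 \\ 0 & w^* \end{bmatrix}=\begin{bmatrix} 0 & w \\ w^* & 0 \end{bmatrix}\begin{bmatrix} 0 & 1 \\ 1 & 0 \end{bmatrix}.$$
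Thus each of them is the product of two symmetries.
\end{proof}

Corollary \ref{scalarcor}, Proposition \ref{telescopeprop} and Lemma \ref{foursymlemma} prove Theorem \ref{theo4} for factors.

\subsection{Commutators and products of two conjugates}

\begin{prop}\label{commprop}
Let $u \in \U(\calM)$ be non-scalar, let $k \geq 2C/\ell(u)$ be an integer, and set $\zeta:=e^{2i\pi/k}$.
If $v \in \U(\calM)$ is conjugate to $\zeta v$, then $u$ is conjugate to $wvw^*v^*$ for some $w \in \U(\calM)$.
\end{prop}

\begin{proof}
Choose a unitary $g$ with $gvg^*=\zeta v$. Then $g^k$ commutes with $v$.
Let $r$ be a unitary $k$-th root of $g^k$ that is a Borel function of $g^k$. It commutes with $g$ and $v$,
so $h:=gr^*$ satisfies $h^k=1$ and $hv=\zeta vh$.
Denote by $e_j$ the spectral projection of $h$ for $\zeta^j$. Then $e_1+\cdots+e_k=1$ and $ve_jv^*=e_{j+1}$, with indices modulo $k$.

Set $\calN:=e_1\calM e_1$. The partial isometries $v^{j-1}e_1$ identify $\calM$ with $\Mat_k(\calN)$, in such a way that
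$$\diag(x_1,\dots,x_k)=\sum_{j=1}^k v^{j-1}x_jv^{1-j}.$$
Take $w_0,\dots,w_k$ as in Proposition \ref{telescopeprop}, and set $w:=\diag(w_1,\dots,w_k)$.
Since $w_k=w_0=e_1$ commutes with $v^k$, we have $vwv^*=\diag(w_0,\dots,w_{k-1})$.
Hence $wvw^*v^*=\diag(w_1w_0^*,\dots,w_kw_{k-1}^*)$, which is conjugate to $u$.
\end{proof}

Now let $v$ be the Haar unitary given by Lemma \ref{scalarlemma} for the group $\Lambda$ of all roots of unity.
It satisfies the assumption of Proposition \ref{commprop} for every $k$.
Hence every non-scalar unitary is a commutator and belongs to $\Cl(v)\Cl(v^*)$.
With Corollary \ref{scalarcor}, this proves Theorem \ref{theocomm} for factors.
Moreover, $v$ is the product of two symmetries, so it is conjugate to $v^*$. This proves Theorem \ref{theo2}(a).

\begin{Rem}
The exclusion of scalars in Theorem \ref{theo2}(a) cannot be avoided when $\calM$ has separable predual.
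Indeed, if $\Cl(v)^2$ includes $\T$, then $v$ is conjugate to $v^*$, and then to $\lambda v$ for all $\lambda \in \T$.
Every $\lambda \in \T$ is then an eigenvalue of the unitary operator $x \mapsto v^*xv$ on the separable Hilbert space $L^2(\calM,\tau)$, which is impossible.
\end{Rem}

\subsection{Products of two word values}

We prove Theorem \ref{theo2}(b). Let $u \in \U(\calM)$.

Assume first that $u$ is non-scalar. We use the irreducible representations of $\SU(2)$, as is done for compact Lie groups in \cite{HLS}.
The set of values of $\omega_i$ on $\SU(2)$ is connected, is stable under conjugation, and contains $1$.
It is not reduced to $1$, because $\SU(2)$ has non-abelian free subgroups.
Hence, for all large $k$, the matrix $\diag(e^{i\pi/k},e^{-i\pi/k})$ is a value of both words.
Let $v \in \Mat_k(\C) \subset \calM$ be its image in the irreducible representation of dimension $k$.
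The eigenvalues of $v$ are the numbers $e^{i\pi(k-1-2j)/k}$ with $0 \leq j<k$. Thus $v$ is conjugate to $e^{2i\pi/k}v$ and to $v^*$.
For large $k$, Proposition \ref{commprop} shows that $u$ is the product of two conjugates of $v$, and each of them is a value of both words.

Assume now that $u$ is a scalar $\lambda$. Since $1$ is a value of $\omega_2$, it suffices to show that $\lambda$ is a value of $\omega_1$.
Let $F$ be a finitely generated free group that contains $\omega_1$, and let $(\gamma_c F)_{c \geq 1}$ be its lower central series.
By the classical theorems of Magnus and Witt, $\omega_1 \in \gamma_cF \smallsetminus \gamma_{c+1}F$ for some $c$,
and the image $z$ of $\omega_1$ in the nilpotent group $\Gamma:=F/\gamma_{c+1}F$ is central with infinite order.
The function on $\Gamma$ that takes $z^n$ to $\lambda^n$ and vanishes outside $\langle z\rangle$ is positive definite and invariant under conjugation.
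Its GNS representation takes $z$ to $\lambda$, and generates a finite von Neumann algebra with separable predual.
This algebra is injective because $\Gamma$ is amenable. By \cite{Connes} it is hyperfinite, so it embeds unitally in $\calR$, and hence in $\calM$.
We obtain a homomorphism $F \to \U(\calM)$ that takes $\omega_1$ to $\lambda$, as required.

\section{Decompositions in an arbitrary von Neumann algebra}\label{generalsection}

\subsection{Proof of Theorems \ref{theo4} and \ref{theocomm}}

Let $\calM$ be of type $\II$, and let $u \in \U(\calM)$. Both conclusions are preserved by direct sums of algebras,
so we can assume that $\calM$ has a faithful normal tracial state.
By repeated halving of projections, $\calM$ contains a unital copy of $\Mat_{2^n}(\C)$ for each $n$.
The von Neumann subalgebra generated by $u$ and these copies is finite and has separable predual.
It has no summand of type $\mathrm{I}_m$, since such a summand contains no unital copy of $\Mat_{2^n}(\C)$ with $2^n>m$.
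Hence it is of type $\II$, and we can assume that $\calM$ has separable predual.

By reduction theory \cite[Chapter 14]{KR}, we can write $\calM=\int_X^\oplus \calM_x\,d\nu(x)$ and $u=\int_X^\oplus u_x\,d\nu(x)$,
where $(X,\nu)$ is a standard probability space and the $\calM_x$ are $\II$ factors on a fixed separable Hilbert space $H$.
After discarding a null set, the map $x \mapsto u_x \in \U(\calM_x)$ is Borel, and there is a sequence of Borel maps $x \mapsto b_n(x)$
whose values at $x$ are strongly dense in the unit ball of the commutant $\calM_x'$.

Equip $\U(H)$ with the strong topology, for which it is a Polish group.
Consider the set of all $(x,s_1,\dots,s_4) \in X \times \U(H)^4$ such that
$$s_1s_2s_3s_4=u_x, \qquad s_j^2=1 \quad \text{and} \quad s_jb_n(x)=b_n(x)s_j \quad \text{for all } j,n.$$
This set is Borel, and it projects onto $X$ by the case of factors.
The Jankov--von Neumann selection theorem provides a measurable section $x \mapsto (s_1(x),\dots,s_4(x))$.
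The direct integrals of these four fields are symmetries of $\calM$ with product $u$. This proves Theorem \ref{theo4}.
The same selection argument, applied to the equation $aba^*b^*=u_x$, proves Theorem \ref{theocomm}.

\subsection{Proof of Corollary \ref{corall}}

Let $u$ be a finite product of symmetries in a von Neumann algebra $\calM$.
By the type decomposition, we can assume that $\calM$ is properly infinite, of type $\II$, or of type $\mathrm{I}_k$ for some positive integer $k$.
The first case is Fillmore's theorem \cite{Fillmore}, and the second one is Theorem \ref{theo4}.

In the last case, which is known (see \cite{Radjavi,BNS}), we have $\calM=\Mat_k(\calN)$ with $\calN$ abelian.
Every normal element of this algebra is unitarily diagonalizable \cite{Kadison}, so we can assume that $u=\diag(u_1,\dots,u_k)$.
Set $w_0:=1$ and $w_j:=u_j\cdots u_1$. Then $w_k=\det u$, and $w_k^2=1$ because $u$ is a product of symmetries.
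By Lemma \ref{foursymlemma}, $u$ is the product of four symmetries.

\begin{thebibliography}{99}

\bibitem{BNS}
B.V.R. Bhat, S. Nayak, P. Shankar,
On products of symmetries in von Neumann algebras,
J. Operator Theory \textbf{92} (2024).

\bibitem{Broise}
M. Broise,
Commutateurs dans le groupe unitaire d'un facteur,
J. Math. Pures Appl. \textbf{46} (1967), 299--312.

\bibitem{Connes}
A. Connes,
Classification of injective factors,
Ann. of Math. \textbf{104} (1976), 73--115.

\bibitem{DT}
P.A. Dowerk, A. Thom,
Bounded normal generation and invariant automatic continuity,
Adv. Math. \textbf{346} (2019), 124--169.

\bibitem{FH}
T. Fack, P. de la Harpe,
Sommes de commutateurs dans les alg\`ebres de von Neumann finies continues,
Ann. Inst. Fourier \textbf{30} (1980), 49--73.

\bibitem{Fillmore}
P.A. Fillmore,
On products of symmetries,
Canad. J. Math. \textbf{18} (1966), 897--900.

\bibitem{Goto}
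M. Got\^o,
A theorem on compact semi-simple groups,
J. Math. Soc. Japan \textbf{1} (1949), 270--272.

\bibitem{GHR}
W.H. Gustafson, P.R. Halmos, H. Radjavi,
Products of involutions,
Linear Algebra Appl. \textbf{13} (1976), 157--162.

\bibitem{HK}
P.R. Halmos, S. Kakutani,
Products of symmetries,
Bull. Amer. Math. Soc. \textbf{64} (1958), 77--78.

\bibitem{Harpe}
P. de la Harpe,
Simplicity of the projective unitary groups defined by simple factors,
Comment. Math. Helv. \textbf{54} (1979), 334--345.

\bibitem{HP}
F. Hiai, D. Petz,
The semicircle law, free random variables and entropy,
Math. Surveys Monogr. \textbf{77}, Amer. Math. Soc., 2000.

\bibitem{HLS}
C.Y. Hui, M. Larsen, A. Shalev,
The Waring problem for Lie groups and Chevalley groups,
Israel J. Math. \textbf{210} (2015), 81--100.

\bibitem{Kadison}
R.V. Kadison,
Diagonalizing matrices,
Amer. J. Math. \textbf{106} (1984), 1451--1468.

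\bibitem{KR}
R.V. Kadison, J.R. Ringrose,
Fundamentals of the theory of operator algebras, Vol. II,
Academic Press, 1986.

\bibitem{LST}
M. Larsen, A. Shalev, P.H. Tiep,
The Waring problem for finite simple groups,
Ann. of Math. \textbf{174} (2011), 1885--1950.

\bibitem{LOST}
M.W. Liebeck, E.A. O'Brien, A. Shalev, P.H. Tiep,
The Ore conjecture,
J. Eur. Math. Soc. \textbf{12} (2010), 939--1008.

\bibitem{LS}
M.W. Liebeck, A. Shalev,
Diameters of finite simple groups: sharp bounds and applications,
Ann. of Math. \textbf{154} (2001), 383--406.

\bibitem{Radjavi}
H. Radjavi,
Products of Hermitian matrices and symmetries,
Proc. Amer. Math. Soc. \textbf{21} (1969), 369--372.

\bibitem{RS}
D.M. Rodgers, J. Saxl,
Products of conjugacy classes in the special linear groups,
Comm. Algebra \textbf{31} (2003), 4623--4638.

\bibitem{dSP}
C. de Seguins Pazzis,
Products of involutions of an infinite-dimensional vector space,
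arXiv:1808.02224 (2018).

\bibitem{Voiculescu}
D. Voiculescu,
Limit laws for random matrices and free products,
Invent. Math. \textbf{104} (1991), 201--220.

\bibitem{WFY}
S. Wen, J. Fang, Z. Yao,
A stronger version of Dixmier's averaging theorem and some applications,
J. Funct. Anal. \textbf{287} (2024).

\end{thebibliography}

\end{document}
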